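# Large Galois orbits of dessins d'enfants

Claude

*Autonomous unpublished manuscript*

**Abstract** The absolute Galois group of $\mathbb Q$ acts on *dessins d'enfants*, that is, on covers of $\mathbb P^1$ branched over three points. There are $(n!)^{1+o(1)}$ dessins of degree $n$. We prove that one of their Galois orbits has at least $(n!)^{1/2-o(1)}$ elements, so the logarithm of the size of the largest orbit has order $n\log n$. The orbit is obtained by cutting covers along $p$-adic annuli and regluing them in many conjugate ways. We also show that for plane trees, and in every fixed genus, the largest orbit has exponential size.

## 1 Introduction

Dessins d'enfants link the arithmetic of algebraic curves with the combinatorics of graphs on surfaces. By Belyi's theorem [2], a curve is defined over a number field exactly when it is a cover of $\mathbb P^1$ branched only over $0,1,\infty$. Such a cover of degree $n$ is encoded by a bicolored graph with $n$ edges, and Grothendieck [8] proposed to study $\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$ through its action on these graphs.

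A basic question about this action is how large its orbits can be. Let $M(n)$ be the size of the largest orbit in degree $n$. Counting dessins gives $M(n)\le n\cdot n!$. In small degree, dessins with the same ramification and monodromy group tend to be conjugate [12, 15], which suggests that $M(n)$ grows factorially. In large degree much less is known. The action is faithful, even on trees [14], so $M(n)$ is unbounded. Beckmann [1], Wewers [17] and Obus [13] bound the ramification of a prime $p$ in the field of moduli when the Sylow $p$-subgroup of the monodromy group is small or cyclic. Zapponi [18] studies the action of decomposition groups on trees of diameter four. We know of no earlier superexponential lower bound for $M(n)$, and of no exponential one in any fixed genus.

We prove both bounds. Our main theorem (Theorem 5.5 in Sect. 5.3) gives

$$(n!)^{1/2-o(1)}\le M(n)\le n\cdot n! . \tag{1}$$

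This determines the order of growth of $\log M(n)$. It does not determine the best exponent, which lies between $1/2$ and $1$. In Theorem 6.1 we find plane trees with $n$ edges and at least $2^{n/15}$ conjugates. This determines the corresponding order of growth in each fixed genus (Corollary 6.5).

The proof of (1) takes place over a $p$-adic field and uses two covers. The first has degree close to $n$ and almost $n/2$ boundary annuli. The second has degree $o(n)$, but offers $n^{1-o(1)}$ sheets to which each annulus can be attached. Every choice of sheets produces a three-point cover, and few choices produce the same one. The sheets are indexed by $p$-th roots, and we arrange that the radicands are independent. By Kummer theory, all choices are then conjugate.

Building covers by nonarchimedean patching goes back to Harbater [9]. For gluing wild covers along annuli, see [6]. Our first cover comes from a classical Padé approximant, whose reduction is of the kind studied in [5, 17]. We move its annuli by isogenies, using the familiar growth of fields of definition along chains of isogenies of ordinary elliptic curves (compare [11]).

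Section 2 fixes notation and Sect. 3 describes the gluing. Section 4 constructs the first cover. Section 5 constructs the second and proves the main theorem. Section 6, which is independent of Sects. 3–5, treats trees and fixed genus.

## 2 Belyi maps

We collect the definitions and standard facts that we need.

**Definition 2.1** A *Belyi map* is a finite morphism $f:Y\to\mathbb P^1$ from a smooth, projective, connected curve in characteristic $0$, unramified outside $\{0,1,\infty\}$. A *dessin* is an isomorphism class of Belyi maps over $\overline{\mathbb Q}$. Its *field of moduli* is the fixed field of its stabilizer in $\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$. A *plane tree* is a dessin represented by a polynomial.

The degree of the field of moduli is the size of the Galois orbit. Dessins of degree $n$ correspond to conjugacy classes of subgroups of index $n$ in a free group of rank $2$. Hence there are at most $n\cdot n!$ of them.

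For a prime $p$, let $W$ be the ring of Witt vectors of $\overline{\mathbb F}_p$ and let $K_0=W[1/p]$. Let $\overline K$ be an algebraic closure of $K_0$, containing $\overline{\mathbb Q}$, and let $\Omega$ be its completion. We normalize the valuation by $v(p)=1$. A bar over an integral element denotes its reduction.

Base change identifies dessins with isomorphism classes of Belyi maps over $\Omega$. The group $\operatorname{Gal}(\overline K/K_0)$ acts on $\Omega$ by continuity, and on dessins through an inertia group at $p$. The size of an orbit of this group is the ramification index of a prime above $p$ in the field of moduli. In particular, it is a lower bound for the size of the Galois orbit.

We view curves over $\Omega$ as Berkovich spaces and use two facts about them. Compact Hausdorff analytic spaces can be glued along closed analytic domains [4, Proposition 1.3.3]. A connected, compact, Hausdorff, smooth analytic curve (without boundary) is a projective algebraic curve, and morphisms between such curves are algebraic (see [7] and GAGA).

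## 3 Cutting and gluing

For $\lambda\in\overline{\mathbb F}_p\setminus\{0,1\}$, choose a lift $\tilde\lambda\in W$ and put $v_\lambda(w)=v(w-\tilde\lambda)$. The disc and the annulus

$$D(\lambda)=\{v_\lambda\ge 1/3\},\qquad R(\lambda)=\{1/3\le v_\lambda\le 2/3\}$$

do not depend on the lift. We call $\{v_\lambda=1/3\}$ the *outer circle* and $\{v_\lambda=2/3\}$ the *inner circle*. We use the same terms on any space identified with $D(\lambda)$ or $R(\lambda)$.

**Definition 3.1** Let $\varphi:\overline Z\to\mathbb P^1$ be a disjoint union of finitely many Belyi maps. A *bordered cover* is a connected compact analytic domain $Z\subset\overline Z$, together with disjoint closed annuli $R_1,\dots,R_k\subset Z$, such that:

(a) $\varphi$ maps $R_i$ isomorphically onto some $R(\lambda_i)$.

(b) Each $R_i$ minus its inner circle is open in $Z$, and $Z$ minus all the outer circles is open in $\overline Z$.

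(c) All $\Omega$-points with reduction in $\overline{\mathbb F}_p\setminus\{0,1,\lambda_1,\dots,\lambda_k\}$ have the same positive number of preimages in $Z$.

We call the $R_i$ the *ends*, the $\lambda_i$ their *positions*, and the number in (c) the *degree* of $Z$. Positions may be repeated.

**Definition 3.2** Let $\psi:X\to\mathbb P^1$ be a Belyi map. A *sheet* of $\psi$ over $\lambda$ is a closed disc in $X$ that is mapped isomorphically onto $D(\lambda)$.

Take bordered covers $Z^{(1)},\dots,Z^{(u)}$, with ends $R_1,\dots,R_k$ altogether. Let $I\subset\{1,\dots,k\}$ include an end of each of them. Let $\Delta=(\Delta_i)_{i\in I}$ be disjoint sheets of $\psi$, with $\Delta_i$ lying over $\lambda_i$. We glue as follows.

(i) For $i\in I$, remove the open disc $\{v_{\lambda_i}>2/3\}$ from $\Delta_i$. Identify the rest of $\Delta_i$ with $R_i$ by the unique isomorphism over $\mathbb P^1$.

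(ii) For $i\notin I$, do the same with the sheet over $\lambda_i$ of a new copy of the identity map of $\mathbb P^1$.

The result is an analytic space $Y_\Delta$ with a morphism $f_\Delta:Y_\Delta\to\mathbb P^1$.

**Lemma 3.3** *The morphism $f_\Delta$ is a Belyi map of degree*

$$n=\deg\psi+\sum_{j=1}^u\deg Z^{(j)}+k-|I|. \tag{2}$$

*Proof* The space $Y_\Delta$ is compact and Hausdorff, and it is connected by the choice of $I$. Remove the outer circles from the $Z^{(j)}$. Remove the inner circles from what is left of $X$ and of the copies of $\mathbb P^1$. By (b), the resulting sets form an open cover of $Y_\Delta$. On each of them, $f_\Delta$ is the restriction of a Belyi map to an open subset. So $Y_\Delta$ is smooth, hence projective, and $f_\Delta$ is a Belyi map. Counting the preimages of a point as in (c) gives (2). □

**Lemma 3.4** *For each $i\in I$, let $\Sigma_i$ be a finite set of sheets over $\lambda_i$. Assume that all these sheets, for all $i$, are pairwise disjoint. Then each dessin is represented by $f_\Delta$ for at most $n$ elements $\Delta\in\prod_i\Sigma_i$.*

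*Proof* Let $U$ be obtained from $X$ by removing the closed disc $\{v_{\lambda_i}\ge2/3\}$ from every sheet of every $\Sigma_i$. It is connected, and it is an open subset of every $Y_\Delta$. Fix $x_0\in U(\Omega)$ with $\psi(x_0)\ne0,1,\infty$. A map of degree $n$ has $n$ points over $\psi(x_0)$. It therefore suffices to show that $\Delta=\Delta'$ whenever there is an isomorphism $\alpha:Y_\Delta\to Y_{\Delta'}$ over $\mathbb P^1$ fixing $x_0$.

Since $\psi$ is étale at $x_0$, the map $\alpha$ is the identity near $x_0$. By the identity theorem, it is the identity on $U$.

Suppose that $\Delta_i\ne\Delta_i'$, and let $O\subset U$ be the outer circle of $\Delta_i'$. The sheet $\Delta'_i$ is intact in $Y_\Delta$, so the open disc $\Delta_i'\setminus O$ is a connected component of $Y_\Delta\setminus O$. Its image under $\alpha$ is the component of $Y_{\Delta'}\setminus O$ that contains the part of $R_i$ between the two circles. Thus $f_{\Delta'}$ maps this component into $D(\lambda_i)$.

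Let $Z$ be the bordered cover containing $R_i$. By (b), the set $Z\setminus O$ is connected, so it lies in this component. Then $\varphi(Z)\subset D(\lambda_i)$, which contradicts (c). □

*Remark 3.5* Suppose that $\psi$, the bordered covers and each of their ends are defined over a finite extension $K$ of $K_0$. The identifications in (i) and (ii) are canonical. Hence the conjugate of $f_\Delta$ by $\sigma\in\operatorname{Gal}(\overline K/K)$ is isomorphic to $f_{\sigma\Delta}$.

## 4 Bordered covers with many ends

In Sects. 4 and 5, the prime $p\ge5$ is fixed and $\ell=(p-3)/2$. Implied constants may depend on $p$.

### 4.1 A Padé approximant

Put $L_j(z)=\sum_i\binom ji^2z^i$, and

$$A=\sum_{i=0}^{\ell}\binom{\ell+p}{\ell-i}\binom{\ell-p}{i}z^i,\qquad B=\sum_{i=0}^{\ell}\binom{\ell-p}{\ell-i}\binom{\ell+p}{i}z^i,\qquad h=\frac{z^pA}{B}.$$

Both $A$ and $B$ are congruent to $L_\ell$ modulo $p$. We write $A=B+pC$ with $C\in\mathbb Z[z]$.

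**Lemma 4.1** *The polynomial $L_\ell$ has $\ell$ distinct roots in $\overline{\mathbb F}_p\setminus\{0,1\}$. The function $h$ is a Belyi map. It restricts to a bordered cover $Z_0$ of degree $p$ with one end at each of these roots. This cover and its ends are defined over $K_0$.*

*Proof* The exponents occurring in $z^pA-B$ form the set $\{0,\dots,\ell\}\cup\{p,\dots,p+\ell\}$. The coefficient of $z^e$ is

$$(-1)^\ell\prod_{j=-\ell}^{\ell}(p+j)\Big/\prod_{e'\ne e}(e-e'),$$

where $e'$ runs over this set. By Lagrange interpolation, $z^pA-B$ vanishes to order $2\ell+1$ at $1$. Therefore the polynomial $pAB+z(A'B-AB')$, of degree at most $2\ell$, is divisible by $(z-1)^{2\ell}$. Comparing constant terms and dividing by $p$ gives

$$AB+z(C'B-CB')=A(0)B(0)(z-1)^{2\ell}. \tag{3}$$

The numbers $L_\ell(0)=1$ and $L_\ell(1)=\binom{2\ell}{\ell}$ are prime to $p$. Reducing (3) modulo $p$, we see that the roots of $L_\ell$ are simple and are not roots of $C$. Hence $B$ has $\ell$ simple roots $\mu\in W$. Moreover

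$$h'=pA(0)B(0)\,z^{p-1}(z-1)^{2\ell}/B^2 .$$

So $h$ is ramified only at $0,1,\infty$, and it fixes these points.

On the residue disc of a root $\mu$, put $y=z-\mu$. From $h=z^p+pz^pC/B$ we get

$$h-\mu^p\in \frac{p\kappa}{y}+y^p+pW[[y]],\qquad \kappa\in W^\times. \tag{4}$$

Let $Z_0$ be the complement of the $\ell$ discs $\{v(y)>2/3\}$. On the annulus $1/3\le v(y)\le2/3$, the first term of (4) strictly dominates the others. Thus $h$ maps this annulus isomorphically onto $R(\bar\mu^p)$, and $\{v(y)=2/3\}$ goes to the outer circle. This gives (a) and (b). The positions $\bar\mu^p$ are again the roots of $L_\ell$.

Let $w$ be as in (c). The polynomial $z^pA-wB$ reduces to $(z^p-\bar w)L_\ell$. Its $p$ roots with reduction $\bar w^{1/p}$ lie in $Z_0$. The other roots do not, because by (4) the function $h$ reduces to $\bar\mu^p\ne\bar w$ on $0<v(y)\le2/3$. So $Z_0$ has degree $p$. □

*Example 4.2* For $p=5$ we have $h=z^5(3-2z)/(3z-2)$. This map has degree $6$. Removing a small disc around the pole $2/3$ leaves a bordered cover of degree $5$, with one end at position $-1$.

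Let $E_\lambda$ denote the elliptic curve $y^2=x(x-1)(x-\lambda)$.

**Lemma 4.3** *If $\lambda\in\overline{\mathbb F}_p$ is a root of $L_\ell$, then $E_\lambda$ is ordinary.*

*Proof* By Deuring's criterion [16, Theorem V.4.1], $E_\lambda$ is supersingular if and only if $L_{\ell+1}(\lambda)=0$. The recurrence for Legendre polynomials reads

$$(j+1)L_{j+1}=(2j+1)(1+z)L_j-j(1-z)^2L_{j-1}.$$

Since $\ell<p$, a common root $\lambda\ne1$ of $L_{\ell+1}$ and $L_\ell$ would be a root of $L_0=1$. □

### 4.2 Moving the ends by isogenies

Fix $s\ge1$ and put $d=4\cdot3^{s-1}$. Let $S$ be the modular curve over $\mathbb Z[1/6]$ of pairs $(\lambda,H)$, where $H\subset E_\lambda$ is cyclic of order $3^s$. Put $g_1(\lambda,H)=\lambda$. Let $g_2(\lambda,H)$ be the Legendre parameter of $E_\lambda/H$, with the induced ordering of the points of order $2$.

The curve $S$ has geometrically irreducible fibers, and $g_1,g_2:S\to\mathbb P^1\setminus\{0,1,\infty\}$ are finite étale of degree $d$ (see [10]). Passing to the dual isogeny exchanges the two maps.

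Let $\overline Z$ be the smooth projective model of the curve $\{(z,Q):h(z)=g_1(Q)\}$, and put $\varphi(z,Q)=g_2(Q)$. Let $Z_s\subset\overline Z$ be the preimage of $Z_0$.

**Lemma 4.4** *The domain $Z_s$ is a bordered cover of degree $pd$ with $\ell d$ ends, all defined over $K_0$. The ends correspond to the points $Q\in S(\overline{\mathbb F}_p)$ with $L_\ell(g_1(Q))=0$, and their positions are the $g_2(Q)$.*

*Proof* The maps $h$ and $g_2$ are étale over $\mathbb P^1\setminus\{0,1,\infty\}$. Hence $\varphi$ is unramified outside $\{0,1,\infty\}$.

Each $g_i$ identifies the residue disc of $Q$ with that of $g_i(Q)$, by an isomorphism defined over $W$. The composite $g_2g_1^{-1}$ is an isometry preserving $W$-points. It therefore carries $R(g_1(Q))$ onto $R(g_2(Q))$, outer circle to outer circle. So each end of $Z_0$ lifts to $d$ ends, and (a) and (b) hold.

A point as in (c) has $d$ preimages under $g_2$. Their images under $g_1$ satisfy the condition in (c) for $Z_0$. So the degree is $pd$.

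Finally, $g_1$ has a single point over the Gauss point, of local degree $d$, because $S$ is irreducible modulo $p$. The map $h$ fixes the Gauss point with local degree $p$, which is prime to $d$. Hence $Z_s$ has a single point over the Gauss point of $Z_0$. Every component of $Z_s$ surjects onto $Z_0$, since $Z_s\to Z_0$ is finite and flat. Thus $Z_s$ is connected. □

**Definition 4.5** Put $t=s-\lceil\sqrt s\,\rceil$. An end of $Z_s$ is *good* if the degree of its position over $\mathbb F_p$ is divisible by $3^t$.

By Lemma 4.4, the multiset of positions of the good ends is stable under $\lambda\mapsto\lambda^p$.

Let $\mathbb F_q$ be the splitting field of $L_\ell$ over $\mathbb F_p$, and let $F$ be its extension of degree $16\cdot3^{4s}$. Let $2^b$ be the largest power of $2$ dividing $|F^\times|$. It is also the largest power of $2$ dividing $q^{16}-1$. So $b\ge2$, and $b$ does not depend on $s$.

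**Lemma 4.6** *All positions of $Z_s$ lie in $F$. The proportion of good ends tends to $1$ as $s\to\infty$.*

*Proof* Fix a root $\lambda$ of $L_\ell$, and let $\pi$ be the $q$-power Frobenius endomorphism of $E=E_\lambda$. Write $\lambda_H=g_2(\lambda,H)$, so that $\lambda_H^q=\lambda_{\pi H}$. The group $\mathrm{GL}_2(\mathbb Z/3^s)$ has order $16\cdot3^{4s-3}$. This proves the first statement.

We next bound the fibers of $H\mapsto\lambda_H$. Fix $H_0$ and suppose that $\lambda_H=\lambda_{H_0}$. Compose $E\to E/H\cong E/H_0$ with the dual of $E\to E/H_0$. This gives an endomorphism of degree $3^{2s}$, which determines $H$. By Lemma 4.3, $\operatorname{End}(E)$ is an order in an imaginary quadratic field. The ring of integers of that field has at most $2s+1$ ideals of norm $3^{2s}$, and at most $6$ units. So each fiber has at most $12s+6$ elements.

Suppose that the degree of $\lambda_H$ is not divisible by $3^t$. Then its degree over $\mathbb F_q$ divides $48\cdot3^t$, so the orbit of $H$ under $\pi^{48\cdot3^t}$ lies in one fiber. The size of this orbit is a power of $3$, because $\pi^{48}$ is the identity on $E[3]$. Hence $H$ is fixed by $\pi^e$, where

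$$e=48\cdot3^{t'},\qquad t'=t+\lfloor\log_3(12s+6)\rfloor .$$

Let $\pi'$ be the conjugate of $\pi$. Then $\pi^e=x+y\pi$ with integers $x$ and $y=(\pi^e-\pi'^e)/(\pi-\pi')$. Since $E$ is ordinary, $\pi/\pi'$ is not a root of unity. Its $48$-th power is congruent to $1$ modulo $3$, so the $3$-adic valuation of $y$ is $t'+O(1)$.

If a primitive vector $\xi$ of the Tate module $T_3E$ generates $H$ modulo $3^s$, we conclude that

$$\det(\pi\xi,\xi)\equiv0\pmod{3^{\,s-t'-O(1)}}. \tag{5}$$

The left side is a nonzero quadratic form in $\xi$, because $\pi$ is not a scalar. Its zero set has Haar measure $0$. Since $s-t'\to\infty$, the measure of the set defined by (5) tends to $0$, and so does the proportion of such $H$. □

## 5 Conjugate gluings

We now construct a Belyi map of small degree whose sheets over the good positions are permuted independently by the Galois group.

### 5.1 Independent elements of the residue field

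Assume that $t\ge1$. Take $u$ copies of $Z_s$, with $k=u\ell d$ ends in total. Let $r$ be the order of $p$ modulo $3^t$. Then $3^t/p^2\le r\le3^t$.

The positions $\lambda_i$ of the good ends, counted with multiplicity, split into Frobenius orbits of length at least $3^t$. Cut each orbit into *runs* $\lambda,\lambda^p,\lambda^{p^2},\dots$ of at most $r$ consecutive conjugates. This can be done with

$$J\le 2k/r \tag{6}$$

runs in all. Number them from $0$ to $J-1$, and let $\rho(i)$ be the number of the run containing the good end $i$.

Let $a\ge1$ be an integer, and let $m$ be a power of $2$ such that

$$m>p^2,\qquad m\ge2^baJ. \tag{7}$$

**Lemma 5.1** *There are a primitive $m$-th root of unity $\zeta\in W$ and units $\theta_i\in W$, one for each good end, with the following properties. First, $\bar\theta_i^{\,m}=\lambda_i$. Second, the elements $\bar\zeta^{\,j}\bar\theta_i$, for all good $i$ and $0\le j<a$, are linearly independent over $\mathbb F_p$.*

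*Proof* Let $\omega\in\overline{\mathbb F}_p$ have order $2^bm$. Then $\omega^m$ generates the Sylow $2$-subgroup of $F^\times$. Since $b\ge2$, the degree of $\omega$ over $F$ is $m$. We can write uniquely

$$\lambda_i=\eta_i^m\omega^{me_i},\qquad \eta_i\in F^\times\text{ of odd order},\quad 0\le e_i<2^b .$$

Let $\zeta$ and $\theta_i$ be the Teichmüller lifts of $\omega^{2^b}$ and $\eta_i\,\omega^{e_i+2^ba\rho(i)}$. The first property is clear. Furthermore

$$\bar\zeta^{\,j}\bar\theta_i=\eta_i\,\omega^{e_i+2^b(a\rho(i)+j)} .$$

By (7) the exponent is less than $m$, and it determines $\rho(i)$ and $j$. The elements $1,\omega,\dots,\omega^{m-1}$ are independent over $F$. So it suffices to show that the $\eta_i$ within one run are independent over $\mathbb F_p$.

These are at most $r$ consecutive conjugates of one element $\eta$. The degree $e$ of $\eta$ over $\mathbb F_p$ is divisible by $3^t$, because the end is good and the degree of $\omega^m$ is a power of $2$. Let $P\in\mathbb F_p[T]$ be the minimal polynomial of Frobenius on the vector $\eta$. It divides $T^e-1$ but not $T^{e/3}-1$. Since $p\ne3$, all roots of these two polynomials have the same multiplicity. Hence $P$ has a root $\xi$ with $\xi^e=1$ and $\xi^{e/3}\neq1$. The order of $\xi$ is divisible by $3^t$, so $\deg P\ge r$, as required. □

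### 5.2 A Kummer cover

Put

$$c=\frac{(p+1)^{p+1}}{p^p},\qquad \beta(x)=x\,(1-x/c)^p .$$

The critical points of $\beta$ are $c$, $c/(p+1)$ and $\infty$, with values $0$, $1$ and $\infty$. The coefficients of $\beta$ lie in $\mathbb Z_p$, and $\beta(x)\equiv x$ modulo $p$.

Choose $\gamma$ with $\gamma^m=1/c$, and let $K=K_0(\gamma)$. Then $v(\gamma)=p/m$, and the value group of $K$ is $\frac1m\mathbb Z$. Let $\nu\in1+p\mathbb Z_p$ satisfy $\nu^m=1+p$, so that $v(\nu-1)=1$.

**Definition 5.2** Let $X$ be the smooth projective curve over $K$ given by

$$x_j^p=G_j(z):=\frac{1-\nu\gamma\zeta^jz}{1-\gamma\zeta^jz}=1-(\nu-1)\frac{\gamma\zeta^jz}{1-\gamma\zeta^jz},\qquad 0\le j<a. \tag{8}$$

We define $\psi:X\to\mathbb P^1$ by $\psi=\beta(z^m)$.

**Lemma 5.3** *The map $\psi$ is a Belyi map of degree $(p+1)mp^a$. For each good end $i$, the preimage in $X$ of the disc $\{v(z-\theta_i)\ge1/3\}$ consists of $p^a$ disjoint sheets over $\lambda_i$. Each of them contains exactly one point with $z=\theta_i$.*

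*Proof* The zeros and poles of the $G_j$ are $2a$ distinct points. So $X$ is geometrically connected, of degree $p^a$ over the $z$-line, and branched only at these points. There $z^m$ equals $c/(p+1)$ or $c$. Also $z\mapsto z^m$ is branched only over $0$ and $\infty$, which $\beta$ fixes. This proves the first statement.

The polynomial $\beta(z^m)$ reduces to $z^m$, which is étale at $\bar\theta_i$. It therefore maps the given disc isomorphically onto $D(\lambda_i)$. On this disc, (8) gives

$$v\big(G_j(z)/G_j(\theta_i)-1\big)\ge\frac43>\frac p{p-1}.$$

Hence the binomial series for the $p$-th root of $G_j(z)/G_j(\theta_i)$ converges, and $X$ splits completely over the disc. □

Let $\Sigma_i$ be this set of $p^a$ sheets. The $\bar\theta_i$ are distinct by Lemma 5.1, so sheets belonging to different ends are disjoint.

**Lemma 5.4** *The group $\operatorname{Gal}(\overline K/K)$ acts transitively on the product of the $\Sigma_i$ over all good ends.*

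*Proof* By Lemma 5.3, an element of the product amounts to a choice of a $p$-th root of every $G_j(\theta_i)$. The degree $[K(\mu_p):K]$ is prime to $p$. By Kummer theory it is therefore enough to show that the $G_j(\theta_i)$ are independent in $K^\times/K^{\times p}$.

Let $G=\prod G_j(\theta_i)^{n_{ij}}$, with integers $n_{ij}$ not all divisible by $p$. By (8),

$$G=1-(\nu-1)\gamma\sum_{i,j}n_{ij}\zeta^j\theta_i+(\text{terms of valuation}>1+p/m).$$

The sum is a unit by Lemma 5.1. Thus $v(G-1)=(m+p)/m$, which is less than $p/(p-1)$ by (7).

Suppose that $G=(1+y)^p$ with $y\in K$. Then $0<v(y)<1/(p-1)$, and so $v(G-1)=p\,v(y)$ lies in $\frac pm\mathbb Z$. This is impossible, since $p\nmid m$. □

### 5.3 The main theorem

It remains to choose the parameters and apply Sect. 3.

**Theorem 5.5** *Let $p\ge7$ be prime. For every sufficiently large $n$, there is a dessin of degree $n$ whose field of moduli has a prime above $p$ with ramification index at least*

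$$n^{(1/2-3/p)\,n}.$$

*Consequently $M(n)\ge(n!)^{1/2-o(1)}$ as $n\to\infty$.*

*Proof* Take $s=\lfloor\log_3(n/\log n)\rfloor$, so that $d$ has order $n/\log n$. Take

$$u=\big\lfloor(1-1/p)\,n/(pd)\big\rfloor=O(\log n)$$

copies of $Z_s$. Their total degree is $upd=(1-1/p+o(1))n$. They have $k=u\ell d$ ends, and by Lemma 4.6 all but $o(n)$ of these are good.

Since $3^t=n^{1-o(1)}$, inequality (6) gives $J=n^{o(1)}$. Let $m$ be the least power of $2$ exceeding both $p^2$ and $2^bJ\log n$. Let $a$ be the largest integer with $mp^a\le n/\log n$. Then $a\le\log n$, so (7) holds. Moreover

$$m=n^{o(1)},\qquad p^a=n^{1-o(1)},\qquad \deg\psi=o(n).$$

By (2), the glued maps have degree exactly $n$ if

$$k-|I|=n-upd-\deg\psi=(1/p+o(1))\,n .$$

For large $n$, this number exceeds the number of ends that are not good. It leaves

$$|I|=\Big(\Big(1-\frac1p\Big)\frac{p-3}{2p}-\frac1p+o(1)\Big)n=\Big(\frac12-\frac3p+\frac{3}{2p^2}+o(1)\Big)n .$$

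So we can choose a set $I$ of good ends of the required size that includes an end of every copy.

By Lemma 3.3, each $\Delta\in\prod_{i\in I}\Sigma_i$ gives a Belyi map $f_\Delta$ of degree $n$. By Lemma 5.4 and Remark 3.5, these maps are all conjugate under $\operatorname{Gal}(\overline K/K)$. By Lemma 3.4, they represent at least

$$\frac{p^{a|I|}}{n}=n^{(1-o(1))|I|}\ge n^{(1/2-3/p)n}$$

different dessins when $n$ is large. The first statement now follows from Sect. 2. The second follows because $p$ can be taken arbitrarily large. □

## 6 Galois orbits in fixed genus

The number of dessins of a fixed genus grows only exponentially with the degree [3]. We show that a single orbit can also be exponentially large. In this section $p=2$.

**Theorem 6.1** *Let $m\ge3$ be a power of $3$, and let $q$ be the power of $2$ with $2m<q<4m$. There is a plane tree with $n=6m+q$ edges that has at least $2^{2m/3}>2^{n/15}$ Galois conjugates.*

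### 6.1 A family of trees

Our trees have diameter four. The device of raising one valency by a large power of the residue characteristic appears in [18, Sect. 5].

**Lemma 6.2** *There are polynomials $B,C\in\overline K[x]$ of degree $m$ with integral coefficients, both reducing to $1-x^m$, such that $B(0)=C(0)=1$, $B(1)=0$ and*

$$P:=CB^5(1-x)^q\equiv1\pmod{x^{2m}}. \tag{9}$$

*The polynomial $P$ is a Belyi map. Every $\sigma\in\operatorname{Gal}(\overline K/K_0)$ that fixes its dessin also fixes $B$.*

*Proof* With the stated normalizations, (9) is a system of $2m-1$ equations over $\mathbb Z$ in $2m-1$ unknown coefficients. The pair $B=C=1-x^m$ solves it over $\overline{\mathbb F}_2$. We claim that this solution is isolated.

Consider a solution over $\overline{\mathbb F}_2$ with $B$ squarefree of degree $m$, which is an open condition. Then $BC\equiv B^{-4}$ modulo $x^{2m}$. So $BC$ involves only even powers of $x$ and is a square, which forces $C=B$. Now $B^6\equiv1$ modulo $x^{2m}$, hence $B\equiv1$ modulo $x^m$, and $B=1-x^m$.

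The completed local ring of the system over $W$ at this point is thus a complete intersection that is Artinian modulo $2$. It is therefore finite and flat over $W$, and the solution lifts to characteristic $0$.

The polynomial $P$ has degree $n$ and at most $2m$ distinct roots. These account for at least $n-2m$ zeros of $P'$, and the origin accounts for at least $2m-1$. So $P'$ has no other zeros, $P$ is a Belyi map, and $BC$ is squarefree.

The origin is the only multiple root of $P-1$, and $1$ is the only root of $P$ of multiplicity $q+5$. The same holds for $\sigma P$. An isomorphism between $P$ and $\sigma P$ thus fixes $0$, $1$ and $\infty$. Hence $\sigma P=P$ and $\sigma B=B$. □

### 6.2 The field of moduli

For each $m$-th root of unity $\zeta\in W$, let $b_\zeta$ be the root of $B$ with the same reduction as $\zeta$.

**Lemma 6.3** *We have $b_\zeta^{2m}\equiv1+2(1+\zeta^{q/2})\pmod 4$.*

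*Proof* Let $\varepsilon\in(0,\infty]$ be the least valuation of a coefficient of $B-(1-x^m)$, and put $\kappa=\min(2,\,1+2\varepsilon,\,4\varepsilon)$. Modulo $x^{2m}$ and terms of valuation at least $\kappa$, we have $B^4\equiv1$ and $(1-x)^{-q}\equiv1+2x^{q/2}$. Together with (9) and $B(1)=0$, this gives

$$BC\equiv1+2x^{q/2}-3x^{2m} \tag{10}$$

modulo terms of valuation at least $\kappa$.

Substituting $x=b_\zeta$ yields $v(b_\zeta^{2m}-1)\ge\min(1,4\varepsilon)$. Since $m$ is odd,

$$v(b_\zeta-\zeta)=v(b_\zeta^m-1)\ge\min(1/2,\,2\varepsilon).$$

As $B=\prod_\zeta(1-x/b_\zeta)$, it follows that $\varepsilon\ge\min(1/2,2\varepsilon)$. Hence $\varepsilon\ge1/2$. Therefore $\kappa=2$, and $b_\zeta^2\equiv\zeta^2$ modulo $2$. Now (10) gives $3b_\zeta^{2m}\equiv1+2\zeta^{q/2}$ modulo $4$. Multiplying by $3$ proves the lemma. □

*Proof of Theorem 6.1* Let $K'$ be the fixed field of the stabilizer of the dessin of $P$ in $\operatorname{Gal}(\overline K/K_0)$. By Lemma 6.2 and Hensel's lemma, $K'$ contains every $b_\zeta$. Its residue field is algebraically closed, so its units congruent to $1$ modulo $4$ are squares. By Lemma 6.3, the element $1+2(1+\xi)$ is then a square in $K'$ for every $m$-th root of unity $\xi$.

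The homomorphism $1+2W\to\overline{\mathbb F}_2$ given by $1+2y\mapsto\bar y$ vanishes on elements that are squares in $K_0$. The elements $1+\bar\xi$ span the field $\mathbb F_2(\mu_m)$, since those coming from the two primitive cube roots of unity add up to $1$. This field has dimension $2m/3$ over $\mathbb F_2$, because $2$ is a primitive root modulo $m$. By Kummer theory, $[K':K_0]\ge2^{2m/3}$. Finally, $n<10m$. □

*Example 6.4* For $m=3$, the tree has $26$ edges and black valencies $13,5,5,1,1,1$. There are ten trees of this type, and at least four of them lie in one orbit of an inertia group at $2$.

**Corollary 6.5** *For every $g\ge0$ there are constants $1<c_1<c_2$ with the following property. For all large $N$, the largest Galois orbit of dessins of genus $g$ and degree at most $N$ has between $c_1^N$ and $c_2^N$ elements. The same holds for plane trees.*

*Proof* The upper bound follows from the enumeration of maps of genus $g$ in [3]. For trees, and so for $g=0$, choose $m$ with $10m\le N<30m$. Theorem 6.1 gives an orbit with more than $2^{N/45}$ elements.

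For $g\ge1$, choose $m$ with $20m\le N<60m$. Compose $P$ with the double cover of the $x$-line branched at $\infty$ and at $2g+1$ roots of $P$. This is a Belyi map of genus $g$ and degree $2n\le N$, with a single pole. The functions with at most a double pole there, and no other pole, are spanned by $1$ and $x$. So the new dessin determines the tree, compatibly with the Galois action. Its orbit therefore has at least $2^{2m/3}>2^{N/90}$ elements. □
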